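\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\1}{\mathbf 1}
\newcommand{\ov}{\overline}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}
\title[Two velocity components in endpoint Besov spaces]{A blow-up criterion for the Navier-Stokes equations with two velocity components in endpoint Besov spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A strong solution to the three-dimensional Navier-Stokes equations cannot blow up while two of its components stay bounded in $\dot B^{-1,q}_\infty$, for any finite $q$. Nothing is assumed on the third component, and no smallness is required. The main step is a self-improvement property: such a bound on two components implies a scale invariant bound on all three.
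\end{abstract}
\maketitle

\section{Introduction}
This note deals with the breakdown of solutions to the Navier-Stokes system in $\R^3$,
\begin{equation*}\tag{NS}
\partial_tu+u\cdot\nabla u-\Delta u+\nabla\pi=0,\qquad \dive u=0,\qquad u|_{t=0}=u_0 .
\end{equation*}
We write $x=(x_h,x_3)$ and $u=(u_h,u_3)$. By a strong solution on $[0,T[$ we mean the solution $u\in C([0,T[;L^3)$ of T.~Kato \cite{kato}, with $\pi=R_iR_j(u_iu_j)$. It is smooth for $t>0$, and it can be continued beyond a finite time $T$ if it is bounded on $\R^3\times]T/2,T[$.

L.~Escauriaza, G.~Seregin and V.~\v Sver\'ak \cite{ess} proved that a bound in $L^\infty(0,T;L^3)$ prevents blow-up. To describe the extensions of their theorem we need Besov spaces of negative regularity. Let $S(\sigma)=\exp(\sigma\Delta)$.

\begin{definition}
For $s>0$, $\dot B^{-s,q}_p$ is the space of tempered distributions $f$ such that $\sigma^{s/2}\|S(\sigma)f\|_p$ belongs to $L^q(d\sigma/\sigma)$, with the corresponding norm. We set $\cB=\dot B^{-1,\infty}_\infty$.
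\end{definition}

For $3<p<\infty$ one has $\dot B^{3/p-1,q}_p\subset\dot B^{-1,q}_\infty\subset\cB$, and also $L^3\subset \dot B^{3/p-1,\infty}_p\subset BMO^{-1}\subset\cB$, where $BMO^{-1}$ is the space of \cite{KT}.

J.-Y.~Chemin and F.~Planchon \cite{CP} replaced $L^3$ in the criterion of \cite{ess} by $\dot B^{3/p-1,q}_p$ with $3<p<\infty$ and $q<2p'$. I.~Gallagher, G.~Koch and F.~Planchon \cite{GKP} reached all finite $p$ and $q$, and a bound along a sequence of times was then shown to suffice \cite{A,AB}. For $p=\infty$, A.~Cheskidov and R.~Shvydkoy \cite{CS} treated small bounds. W.~Wang and Z.~Zhang \cite{WZ} allowed $u_h\in L^\infty_tBMO^{-1}$ with $u_h(T)\in VMO^{-1}$, provided that $u_3$ is bounded in $\dot B^{3/p-1,q}_p$ with $p,q<\infty$; see \cite{LZ} for a variant in $\cB$. All these works assume a critical bound on every component. Criteria of Serrin's type on two components alone can be found in \cite{BC,WZZ}.

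Our main result reaches $p=\infty$, for every finite $q$, with two components only.

\begin{thm}\label{th1}
Let $u$ be a strong solution to (NS) on $[0,T[$, with $T<\infty$ and $u_0\in L^3$. If, for some $q<\infty$,
\[
\sup_{t\in[0,T[}\|u_h(t)\|_{\dot B^{-1,q}_\infty}<+\infty,
\]
then $u$ extends as a strong solution beyond $T$.
\end{thm}

By the embeddings above, this contains Theorems 1 and 2 of \cite{CP} and, for $L^3$ data, the criterion of \cite{GKP}. The same proof removes the hypothesis on $u_3$ from the theorem of \cite{WZ}.

\begin{thm}\label{th2}
The conclusion of Theorem \ref{th1} also holds if $u_h\in L^\infty(0,T;BMO^{-1})$ and
\begin{equation}\label{trace}
\lim_{\sigma\to0}\sigma^{1/2}\|S(\sigma)u_h(T)\|_\infty=0 .
\end{equation}
\end{thm}

Here $u(T)$ is the weak limit of $u(t)$, which will be seen to exist. Condition \eqref{trace} holds if $u_h(T)\in VMO^{-1}$. Both theorems rest on the following self-improving bound, which is the heart of the paper.

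\begin{thm}\label{th3}
Let $X$ be $\dot B^{-1,q}_\infty$ with $q<\infty$, or $BMO^{-1}$. Let $u$ be a strong solution on $[0,T[$ such that $\|u_0\|_3\le M$ and $\|u_h(t)\|_X\le M$ for all $t$. Then
\[
\sup_{t\in[0,T[}\|u(t)\|_{\cB}\le C(X,M).
\]
\end{thm}

One should not expect Theorem \ref{th1} to hold for $q=\infty$. It would exclude singularities with $|u|\le C/(|x|+\sqrt{T-t})$, whereas a Type I, discretely self-similar blow-up has been announced by Alp\"oge and Buckmaster (see \cite[\S1.3]{LR}); we make no use of that announcement. We do not know whether Theorem \ref{th3} holds with $X=\cB$.

Let us explain why Theorem \ref{th3} is true. If $u_3$ has size $W\gg1$ at frequency one, then $\partial_3u_3=-\dive_hu_h$ forces it to be a jet of length at least of order $W$. Such a jet should obey a maximum principle. However, small eddies act on it through a stress which is not small and has no obvious sign. We recover the sign from the local energy identity, by means of an entropy which depends on the local averages of both $u_3$ and $|u|^2$. The error is summable over the averaging scales, up to a factor $(\log W)^{1-2/q}$. As about $\log W$ scales are available, one of them gives a gain $(\log W)^{-2/q}$. We then iterate on level sets in the manner of De Giorgi.

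Averaged energy balances go back to \cite{CET,DR}, and De Giorgi's method was applied to (NS) in \cite{V}. The passage from one entropy to others has an analogue for Burgers' equation \cite{DOW}.

We write $a\lesssim b$ for $a\le Cb$, and $\langle y\rangle=(1+|y|^2)^{1/2}$. We may assume $q\ge2$, and we set $q=2$ when $X=BMO^{-1}$.

\section{From the self-improved bound to the blow-up criteria}
For $z=(x,t)$ let $Q(z,r)=B(x,r)\times]t-r^2,t[$. Under the assumptions of Theorem \ref{th3}, there is $C_0$ such that
\begin{equation}\label{typeI}
\sup_{t-r^2<s<t}\int_{B(x,r)}|u(s)|^2+\int_{Q(z,r)}\bigl(|\nabla u|^2+|u|^4+|\pi|^2\bigr)\le C_0r
\end{equation}
on every cylinder where $u$ is defined. That a bound in $\cB$ controls the scaled energies is due to G.~Seregin and D.~Zhou \cite{SZ}; the form \eqref{typeI} is proved in Remark \ref{remI}. In particular, by the equation, $u(t)$ has a weak limit $u(T)$ in $L^2_{loc}$.

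Let $\mathcal A$ be the set of suitable weak solutions $v$ on $\R^3\times]-\infty,0]$, weakly continuous in time, which satisfy \eqref{typeI} on all cylinders. Set $\mathsf C(z,r)=r^{-2}\int_{Q(z,r)}|v|^3$. We use three classical facts \cite{CKN,ess}.

\smallskip
(F1) \emph{Compactness.} A sequence of suitable solutions satisfying \eqref{typeI}, on time intervals which exhaust $]-\infty,0]$, has a subsequence converging to an element of $\mathcal A$. The convergence is strong in $L^3(Q(0,r))$ for all $r$, and weak in $L^2_{loc}$ at each time $t\le0$.

(F2) \emph{$\e$-regularity.} There are $\e_0,c>0$, depending on $C_0$, such that if $\mathsf C(z,r)\le2\e_0$, then each $\nabla^jv$ is continuous on $\ov{Q(z,cr)}$ and bounded there by $C_jr^{-1-j}$. (Splitting off the harmonic part of the pressure bounds its scaled $L^{3/2}$ integral on $Q(z,\theta r)$ by $C(\theta+\theta^{-2}\e_0)$, so the usual criterion applies.)

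(F3) \emph{Unique continuation.} If $v\in\mathcal A$ and $\omega=\curl v$ vanishes on $B\times]-1,0[$ for some ball $B$, then $v=0$ for $-1<t<0$. Indeed, for almost every $t$ all points of $\R^3\times\{t\}$ are regular. By \cite[Theorem 4.1]{ess}, a solution of $|\partial_t\omega-\Delta\omega|\le C(|\omega|+|\nabla\omega|)$ in a cylinder which vanishes to infinite order at the centre of the top vanishes on the whole top. Hence $v(t)$ is harmonic, and it is zero by \eqref{typeI}.

\begin{prop}\label{rigid}
If $v\in\mathcal A$ and $v(0)=0$, then $v$ is bounded near each point of $\R^3\times\{0\}$.
\end{prop}

We first deduce Theorems \ref{th1} and \ref{th2} from this proposition and Theorem \ref{th3}. In the case of Theorem \ref{th1}, Fatou's lemma gives $u_h(T)\in\dot B^{-1,q}_\infty$. Since $\|S(\sigma)f\|_\infty$ is monotone in $\sigma$, \eqref{trace} holds in both cases.

If $u$ does not extend, there are $x_n$ and $t_n\to T$ with $|u(x_n,t_n)|\to\infty$. By (F2), there are $r_n\to0$ such that $\mathsf C((x_n,T),r)\ge\e_0$ for $r_n\le r\le\sqrt T$. With $\lambda_n=\sqrt{r_n}$, apply (F1) to $\lambda_nu(x_n+\lambda_nx,T+\lambda_n^2t)$. The limit $v\in\mathcal A$ satisfies
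\begin{equation}\label{sing}
\mathsf C(0,r)\ge\e_0\quad\text{for all }r>0,
\end{equation}
and $v_h(0)=0$ by \eqref{trace}. Thus $v_3(0)$ does not depend on $x_3$, and \eqref{typeI} shows that it belongs to $L^2(\R^2)$. Therefore $\lambda v(\lambda x,0)\to0$ in $L^2_{loc}$ as $\lambda\to0$. A second blow-up at the origin gives an element of $\mathcal A$ which vanishes at time $0$ and satisfies \eqref{sing}. This contradicts Proposition \ref{rigid}.\qed

\medskip
In Proposition \ref{rigid}, $v$ is not known to be regular near spatial infinity, so the backward uniqueness theorem of \cite{ess} does not apply. Instead we enlarge a ball of regularity continuously. Fix $\beta_*\ge0$ and $\chi\in C_c^\infty(]-1,1[)$ with $0\le\chi\le1=\chi(0)$. For $0\le\beta\le\beta_*$ and $\xi\in\R$, let
\[
\psi=1+\beta\chi\bigl(\log\log(1/t)-\xi\bigr)-|x|^2,\qquad
\varphi=\frac{\psi}{8t}-K\log\psi+(K+5)\log t .
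\]
This is a Gaussian weight as in \cite{ess}, made more convex near $\{\psi=0\}$.

\begin{lemma}\label{carleman}
For each $K\ge1$ there is $t_0>0$, independent of $\beta$ and $\xi$, such that for $g$ compactly supported in $\{0<t<t_0,\ \psi>t\log(1/t)\}$,
\[
K\iint e^{2\varphi}\psi^{-2}\bigl(|\nabla g|^2+t^{-2}|g|^2\bigr)\le C(\beta_*)\iint e^{2\varphi}|\partial_tg+\Delta g|^2 .
\]
\end{lemma}
\begin{proof}
Let $f=e^\varphi g$ and $b=|\nabla\varphi|^2-\varphi_t$. Then $e^\varphi(\partial_t+\Delta)g=\mathsf Sf+\mathsf Af$, with $\mathsf S=\Delta+b$ and $\mathsf A=\partial_t-2\nabla\varphi\cdot\nabla-\Delta\varphi$. Integration by parts gives
\begin{gather*}
2\iint\mathsf Sf\,\mathsf Af=\iint4\nabla^2\varphi(\nabla f,\nabla f)+Vf^2,\\
V=\varphi_{tt}-4\nabla\varphi\cdot\nabla\varphi_t+4\nabla^2\varphi(\nabla\varphi,\nabla\varphi)-\Delta^2\varphi .
\end{gather*}
Here $\nabla\varphi=(\frac{2K}\psi-\frac1{4t})x$ and $\nabla^2\varphi=(\frac{2K}\psi-\frac1{4t})\mathrm{Id}+\frac{4K}{\psi^2}x\otimes x\ge-\frac1{4t}\mathrm{Id}$. Let $m=\frac3{2t}+\frac K{\psi^2}$. Since $\int m|\nabla f|^2=\int(mb+\frac12\Delta m)f^2-\int mf\mathsf Sf$, we obtain
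\[
\iint|\mathsf Sf+\mathsf Af|^2\ge\iint\Bigl(m-\frac1t\Bigr)|\nabla f|^2+\Bigl(V-mb-\frac{\Delta m}2-\frac{m^2}4\Bigr)f^2 .
\]
On our domain $t/\psi$, $t|\psi_t|$ and $t^2|\psi_{tt}|$ tend to zero uniformly as $t\to0$. With $Z=t^{-3}+t^{-2}\psi^{-2}$, it follows that $|\Delta m|+m^2=o(Z)$ and
\[
b=\frac{2\psi+|x|^2+o(1)}{16t^2},\qquad V=\frac{4\psi+3|x|^2}{16t^3}+\frac{K|x|^4}{t^2\psi^2}+o(Z).
\]
The coefficient of $f^2$ is therefore
\[
\frac{\psi+\frac32|x|^2}{16t^3}+\frac K{t^2\psi^2}\Bigl(|x|^4-\frac{2\psi+|x|^2}{16}\Bigr)+o(Z).
\]
Recall that $\psi+|x|^2\ge1$. If $\psi\le1/2$, the bracket is at least $5/32$. If $\psi\ge1/2$, the second term is $o(t^{-3})$. So for small $t$ the coefficient exceeds $K/(20t^2\psi^2)$. We conclude by noting that $|\nabla\varphi|\le C(\beta_*)/t$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rigid}]
If $\mathsf C(z,r)\ge\e_0$, then $\int_{Q(z,r)}|v|^4\gtrsim r$. For small $r$ this cannot hold at all points of $B(0,1)\times\{0\}$. By (F2), after a translation and a rescaling, all $\nabla^jv$ are thus continuous on $\ov{B(0,2)}\times[-1,0]$. Fix $x_*\in\R^3$ and let $\beta_*=|x_*|^2$. From now on we reverse time, so that $t>0$.

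Set $r(t)=K't\log(1/t)$, and consider on $\{\psi\ge0,\ 0<t\le t_0\}$ the inequalities
\begin{equation}\label{boot}
\mathsf C((x,t),r(t))\le\e_0,\qquad \psi|v|+\psi^2|\nabla v|\le H .
\end{equation}
The constants are chosen in the order $H,K,K',t_0$. If $H$ is large and $t_0$ is small, both inequalities are strict for $\beta=0$. We claim that, for all large $\xi$ and all $\beta\le\beta_*$, if \eqref{boot} holds then it holds strictly. Only a compact time interval is affected by $\beta$, so continuity and (F2) then give \eqref{boot} for $\beta=\beta_*$. Taking $\xi=\log\log(1/t)$, we find that $|v(x,t)|\le2H$ for $x$ near $x_*$ and all small $t$, as required.

Assume \eqref{boot}. Strictness has to be checked only at the times affected by $\beta$, and these tend to zero as $\xi\to\infty$. By (F2) and the vorticity equation,
\begin{equation}\label{poly}
|\nabla^jv|\lesssim r(t)^{-1-j}\le t^{-1-j},\qquad|\partial_t\nabla^j\omega|\lesssim t^{-4-j}.
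\end{equation}
Moreover $|\partial_t\omega+\Delta\omega|\le H(\psi^{-1}|\nabla\omega|+\psi^{-2}|\omega|)$.

Let $\zeta$ be a product of cut-offs in $t$ and in $\psi/(t\log(1/t))$, supported in the domain of Lemma \ref{carleman}, and equal to $1$ for $t\le t_0/2$, $\psi\ge2t\log(1/t)$. We apply the lemma to $\zeta\omega$. To justify this near $t=0$, extend $\omega$ by zero, which is possible since $\omega(0)=0$, use $\zeta(x,t)\omega(x,t-\tau)$, and let $\tau\to0$. By uniform continuity the bounds above persist, up to a factor $2$, for small $\tau$.

For $K\gg H^2$ the lower order terms are absorbed. The terms with derivatives of $\zeta$ are $O(t^{-4})$. They are supported where $t\ge t_0/2$ or $\psi\le2t\log(1/t)$, and in the latter region $e^\varphi\le t^4$. Hence
\[
\iint_{\{\zeta=1\}}t^{2K+10}e^{\psi/4t}|\omega|^2\le C,
\]
uniformly in $\beta$ and $\xi$. Where $\psi\ge r(t)/2$ we have $e^{\psi/4t}\ge t^{-K'/8}$. Interpolate with \eqref{poly} on cylinders of radius $t$. If $K'$ is large, we get for small $t$
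\begin{equation}\label{small}
|\omega|+|\nabla\omega|\le1\quad\text{on }\{\psi\ge r(t)\}.
\end{equation}

Consider the second inequality in \eqref{boot}. Where $\psi\le2r(t)$, use \eqref{poly}. Where $\psi\ge2r(t)$, we have $|\Delta v|\lesssim1$ on a ball of radius comparable to $\psi$, and we use \eqref{typeI} and interior elliptic estimates. In both cases $\psi|v|+\psi^2|\nabla v|\le C(C_0,\beta_*)$, and we choose $H$ larger than this constant.

Suppose finally that, along a sequence $\xi_n\to\infty$, the first inequality is an equality at $(x_n,t_n)$. Let $r_n=r(t_n)$. On the time interval $[t_n,t_n+r_n^2]$, $\psi$ varies by $O(r_n^2/(t_n\log(1/t_n)))=O(r_n)$. So \eqref{small} holds throughout this interval on a fixed ball of radius $r_n$ at distance $O(r_n)$ from $x_n$. Rescale by $r_n$ around $(x_n,t_n)$ and use (F1). The limit satisfies $\mathsf C(0,1)=\e_0$ together with the hypothesis of (F3), which is absurd.
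\end{proof}

\section{From two components to three}
In this section $u$ is a strong solution on an interval $[-T_*,0]$, with
\begin{equation}\label{hyp}
\|u(-T_*)\|_3\le M,\qquad\|u_h(t)\|_X\le M,\qquad\|u(t)\|_\cB\le W .
\end{equation}
These assumptions are invariant under scaling and translation in space. Constants may depend on $M$ and $q$, but not on $W$ or $T_*$. We take $W$ large and set
\[
\Lambda=\log W,\qquad\Theta=\Lambda^{1/2-1/q},\qquad\delta=W^{-2}.
\]

\begin{prop}\label{key}
If \eqref{hyp} holds and $W$ is large enough, then $|S(1)u_3(0,0)|<W/2$.
\end{prop}

This implies Theorem \ref{th3}. Indeed, $\|u(t)\|_\cB$ is continuous and initially $O(M)$. If it reaches a large value $W$, we stop at the first such time, then translate and rescale so that $|S(1)u(0,0)|\ge3W/4$. Since $|S(1)u_h|\lesssim1$, this contradicts the proposition.

\subsection{Energy estimates on long cylinders}
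Fix a radial $\eta\in C_c^\infty(B(0,1))$ with $\eta\ge0$ and $\int\eta=1$, and let $\eta_r=r^{-3}\eta(\cdot/r)$. From $g=S(1)g-\int_0^1S(\sigma)\Delta g\,d\sigma$ and scaling,
\begin{equation}\label{dual}
\Bigl|\int fg\Bigr|\lesssim\|f\|_\cB\|g\|_{W^{2,1}},\qquad\|\nabla^j\eta_r*f\|_\infty\lesssim r^{-1-j}\|f\|_\cB .
\end{equation}
Let $\mathcal M_{r_0}$ be the maximal operator over balls of radius at most $r_0$. Recall that
\begin{equation}\label{hed}
r^{-3}\int_{B(y,r)}|f-f(y)|\lesssim r\,\mathcal M_{r_0}(\nabla f)(y),\qquad r\le r_0 .
\end{equation}
Let $\varphi$ be a weight with $|\nabla\varphi|\lesssim\varphi$. By a decomposition into unit cubes, $\mathcal M_{r_0}$ and Calder\'on-Zygmund operators with compactly supported kernel are bounded on $L^p(\varphi)$, $1<p<\infty$. Optimizing $|f|\lesssim r\mathcal M_1(\nabla f)+\|f\|_\cB/r$ over $r\le1$ gives $|f|^2\lesssim\|f\|_\cB(\mathcal M_1(\nabla f)+|f|)$. We obtain a local form of the refined Sobolev inequality of \cite{GMO}:
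\begin{equation}\label{L4}
\int\varphi|f|^4\lesssim\|f\|_\cB^2\int\varphi\bigl(|f|^2+|\nabla f|^2\bigr).
\end{equation}

Set $U=\eta_\delta*u$. The next lemma is the only place in this section where $X$ cannot be replaced by $\cB$.

\begin{lemma}\label{stream}
For $\delta\le\ell\le1$ we have $U_h=\eta_\ell*u_h+\dive\Phi$, where $|\Phi|+\delta|\nabla\Phi|\lesssim\Lambda$, and the mean of $|\Phi|^6$ on any ball of radius $\ell$ is $O(\Theta^6)$.
\end{lemma}
\begin{proof}
Let $f$ be a component of $u_h$, and $\zeta(x)=x\eta(x)$. As $\partial_r\eta_r=-\dive\zeta_r$, we may take $\Phi=\int_\delta^\ell\zeta_r*f\,dr$. The pointwise bounds, and $|\eta_\ell*\Phi|\lesssim1$, follow from \eqref{dual}. Since $\zeta$ is a gradient, $\Phi=(\eta_\delta-\eta_\ell)*\nabla\Delta^{-1}f$. This is bounded in $BMO$ if $X=BMO^{-1}$. Otherwise, the Littlewood-Paley blocks satisfy
\[
\|\dot\Delta_j\Phi\|_\infty\lesssim\min\bigl(1,2^j\ell,(2^j\delta)^{-1}\bigr)\,2^{-j}\|\dot\Delta_jf\|_\infty ,
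\]
and H\"older's inequality gives $\|\Phi\|_{BMO}\lesssim(\sum_j\|\dot\Delta_j\Phi\|_\infty^2)^{1/2}\lesssim\Theta$. We conclude by the John-Nirenberg inequality.
\end{proof}

Split the Newtonian kernel smoothly as $\sum_L\Gamma_L$, $L=1,2,4,\dots$, where $\Gamma_1$ is supported in $|x|\le1$ and the other $\Gamma_L$ in $L/4\le|x|\le L$. Then $\pi=\sum_L\pi_L$, with $\pi_L=\partial_i\partial_j\Gamma_L*(u_iu_j)$. We measure functions on cylinders of radius $1$ and height $W$:
\[
\|f\|_{p,*}^p=\sup_{y,I}\ \frac1W\int_I\int_{|x_h-y_h|<1,\ |x_3-y_3|<W}|f|^p\,dx\,dt,
\]
where $I\subset[-T_*,0]$ is an interval of length at most $1$. These norms are invariant under translations in space, so Young's convolution inequality holds for them.

\begin{lemma}\label{energy}
We have $\|u\|_{2,*}+\|\nabla u\|_{2,*}\lesssim W\Lambda^4$, $\|u\|_{4,*}\lesssim W\Lambda^2$ and $\|u_h\|_{4,*}\lesssim W^{1/2}\Lambda^2$. Moreover, for all $t$, $y$ and $L>0$,
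\begin{equation}\label{morrey}
\int_{|x_h-y_h|<L,\ |x_3-y_3|<WL}|u(t)|^2\lesssim W^3\Lambda^4L .
\end{equation}
\end{lemma}
\begin{proof}
Let $\varphi$ be a translate of $W^{-1}\exp(-\langle x_h\rangle-\langle x_3/W\rangle)$. Set $E=\int\varphi|u|^2$, $D=\int\varphi|\nabla u|^2$ and $Y^2=E+D$. Let $\mathcal E<\infty$ be the supremum of $E$ over all times and translates. With $N=|u|^2+2\pi_1$,
\[
E'+2D=\int|u|^2\Delta\varphi+\int Nu\cdot\nabla\varphi+2\sum_{L\ge2}\int\pi_Lu\cdot\nabla\varphi .
\]
By \eqref{L4}, $\|N\|_{L^2(\varphi)}\lesssim WY$. As $|\partial_3\varphi|\le\varphi/W$, the contribution of $u_3$ to the second integral is $O(Y\sqrt E)$. That of $u_h-U_h$ is $O(\delta WY^2)$.

By Lemma \ref{stream} with $\ell=1$, $U_h\cdot\nabla_h\varphi=f_0+\dive f_1$, where $|f_n|+\delta|\nabla f_n|\lesssim\Lambda\varphi$. Splitting the singular integral at radius $\delta$ gives $|\nabla^2\Gamma_1*f_n|\lesssim\Lambda^2\varphi$. Moving the singular integral onto $f_n$ and the divergence onto $u\otimes u$, we find that $U_h$ contributes $O(\Lambda^2Y\sqrt E)$.

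For $L\ge2$ we have $\int\varphi|\nabla^j\pi_L|\lesssim L^{-j}\mathcal E$. By \eqref{dual}, applied separately to $u_h$ and $u_3$, $|\int\pi_Lu\cdot\nabla\varphi|\lesssim\mathcal E$. Writing this term as $-\int\varphi u\cdot\nabla\pi_L$, we also get the bound $W\mathcal E/L$. The sum over $L$ is thus $O(\Lambda\mathcal E)$, and altogether
\[
E'+D\lesssim\Lambda^4\mathcal E .
\]
By \eqref{L4}, $E^2\lesssim W^2(E+D)$. Hence $E$ decreases whenever $E^2\ge CW^2\Lambda^4\mathcal E$. Initially $E\le\|\varphi\|_3M^2\lesssim1$. Therefore $\mathcal E\lesssim W^2\Lambda^4$, and $\int_ID\lesssim W^2\Lambda^8$. The $L^4$ bounds follow from \eqref{L4}, and \eqref{morrey} follows by scaling.
\end{proof}

\begin{remark}\label{remI}\rm
For fixed $W$, \eqref{morrey} gives $|\pi_L|\le C(W)L^{-2}$ for $L\ge2$, while $\pi_1$ is controlled locally in $L^2$ by $|u|^2$. So Lemma \ref{energy} yields \eqref{typeI} for $r=1$, and then for all $r$ by scaling.
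\end{remark}

Next we show that the pressure is much smaller than $W^2$.

\begin{lemma}\label{pressure}
We have $\pi=\pi'+\pi''$, with $\sum_{j\le2}\|\nabla^j\pi'\|_{1,*}\lesssim W^{7/4}\Lambda^C$ and $\|\pi''\|_{4/3,*}\lesssim W^{5/4}\Lambda^C$.
\end{lemma}
\begin{proof}
Since $\dive u=0$, we have $\dive(u_3\partial_3u)=\partial_3(u_h\cdot\nabla_hu_3)-\dive_h(u_h\partial_3u_3)$. Hence $\partial_i\partial_j(u_iu_j)=\dive F$ with $|F|\lesssim|u_h||\nabla u|$. By Lemma \ref{energy}, $F$, $\pi_1$ and $\nabla\pi_1$ are $O(W^{3/2}\Lambda^C)$ in the norm $\|\cdot\|_{4/3,*}$. With $\lambda=W^{-1/4}$, both $\pi''=\pi_1-\eta_\lambda*\pi_1$ and the part $\eta_\lambda*\pi_1$ of $\pi'$ satisfy the stated bounds. For $L\ge2$ and $j\le2$,
\[
\|\nabla^j\pi_L\|_{1,*}\lesssim\Lambda^C\min(LW^{3/2},W^2/L).
\]
The first bound comes from $\|\nabla\Gamma_L\|_{W^{2,1}}\lesssim L$. The second comes from \eqref{morrey}, because $|\nabla^{j+2}\Gamma_L|\lesssim L^{-3}$ and a ball of radius $L$ meets a cylinder of radius $1$ in a volume $O(L)$. It remains to sum over $L$.
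\end{proof}

\subsection{An entropy inequality for local averages}
Let $W^{-1/50}\le\ell\le1$. We average with the probability density
\[
\rho(x)=\frac{c}{W\ell^4}\exp(-s(x)),\qquad s(x)=\Bigl\langle\frac{x_h}\ell\Bigr\rangle+\Bigl\langle\frac{x_3}{W\ell^2}\Bigr\rangle .
\]
It satisfies $|\nabla^j\rho|+W\ell^2|\nabla^j\partial_3\rho|\lesssim\ell^{-j}\rho$. We write $\ov f(x)=\int\rho(x-y)f\,dy$, where $f$ may depend on both $x$ and $y$. Set $w=u/W$ and
\[
v=\ov{w_3},\qquad e=\ov{|w|^2},\qquad d=\ov{|\nabla w|^2},\qquad z=w(y)-(0,0,v(x)),
\]
\[
k=e-v^2=\ov{|z|^2},\qquad\mu=\bigl(\ov{|z|^{10/3}}\bigr)^{3/10}\ge\sqrt k .
\]
With $R=\Lambda^2$, we use the weight
\[
\phi(x,t)=W^{-1}\exp\bigl(t/R-\langle x_h/R\rangle-\langle x_3/(RW)\rangle\bigr).
\]
Note that $\iint\phi|f|\lesssim R^4\|f\|_{1,*}$, where $\iint$ is over $\R^3\times[-T_*,0]$. For a level $\theta>0$ define
\[
\mathcal D(\ell,\theta)=\iint\phi\,d\,\1_{\{e\ge\theta^2\}},\qquad\mathcal N(\ell,\theta)=\int\phi\,(e-\theta^2)_+\,dx\Big|_{t=0}.
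\]
Levels will not depend on $W$, and constants may depend on them.

\begin{lemma}\label{entropy}
There is an absolute constant $\kappa>1$ such that, with $\Omega=\{\theta^2\le e\le\kappa^2\theta^2\}$ and $\nu=\ov{|w|^{10/3}}\,\1_{\{e\ge\theta^2\}}$,
\[
(\mathcal N+\mathcal D)(\ell,\kappa\theta)\lesssim\frac{\Theta^2}{\ell^2}\iint_\Omega\phi\,\mu^{10/3}+\frac1\Lambda\iint\phi\,\nu+W^{-1/10}.
\]
\end{lemma}
\begin{proof}
\emph{The averaged equations.} Averaging the equation for $u_3$ and the local energy identity gives
\begin{align*}
(\partial_t+\ov U\cdot\nabla)v+\dive A&=r_1,&A&=\ov{Uz_3}-\nabla v,\\
(\partial_t+\ov U\cdot\nabla)e+\dive(2vA+J)+2d&=r_2,&J&=\ov{U|z|^2}-\ov U\,k-\nabla k,
\end{align*}
where
\[
r_1=-W^{-1}\partial_3\ov\pi-\dive\ov{(u-U)w_3},\qquad r_2=-2W^{-2}\dive\ov{\pi u}-\dive\ov{(u-U)|w|^2}.
\]
In $r_1$ and $r_2$ we put the derivatives on $\rho$. By \eqref{dual}, $|\dive\ov{\pi'u}|\lesssim\ell^{-4}\sum_{j\le2}\ov{|\nabla^j\pi'|}$. Also $|\dive\ov{\pi''u}|\lesssim\ell^{-2}\,\ov{|\pi''|(|u_h|+|w_3|)}$, and $\|u-U\|_{2,*}\lesssim\delta W\Lambda^4$. Lemmas \ref{energy} and \ref{pressure} then yield
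\begin{equation}\label{rem}
\|r_1\|_{1,*}+\|r_2\|_{1,*}\lesssim\ell^{-4}W^{-1/4}\Lambda^C\lesssim R^{-4}W^{-1/10}.
\end{equation}

\emph{Gradients and fluxes.} We have $\nabla v=\ov{\nabla w_3}=\int\nabla\rho\,z_3$ and $\nabla k=2\ov{z_i\nabla w_i}=\int\nabla\rho\,|z|^2$. With $g=\min(\sqrt d,\sqrt k/\ell)$, it follows that
\begin{equation}\label{grad}
|\nabla v|\lesssim g,\quad|\nabla k|\lesssim\sqrt k\,g,\quad|\partial_3v|\lesssim\frac{\sqrt k}{W\ell^2},\quad|\partial_3k|\lesssim\frac k{W\ell^2}.
\end{equation}
Write $A=A'+A''$ and $J=J'+J''$, where the vertical vectors $A'',J''$ collect the terms containing $U_3$. These do not change when $U_3(y)$ is replaced by $U_3(y)-Wv(x)=W\eta_\delta*z_3$. For the terms containing $U_h$, Lemma \ref{stream} and an integration by parts give
\[
|\ov{U_hf}|\lesssim\Theta\,\Bigl(\ov{(|\nabla_yf|+|f|/\ell)^{6/5}}\Bigr)^{5/6},
\]
which we apply to $f=1$, $z_3$ and $|z|^2$. Thus
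\begin{equation}\label{flux}
\begin{aligned}
|A'|&\lesssim\Theta(\sqrt d+\mu/\ell),&\qquad|A''|&\lesssim Wk,\\
|J'|&\lesssim\Theta\mu(\sqrt d+\mu/\ell),&|J''|&\lesssim W\mu^3 .
\end{aligned}
\end{equation}

\emph{The entropy.} Let $\Sigma$ be smooth and nondecreasing, with $\Sigma(\tau)=0$ for $\tau\le0$, $\Sigma(\tau)=\exp(-1/\tau)$ for small $\tau>0$, and $\Sigma(\tau)=1$ for $\tau\ge1$. Then $\Sigma''\ge-C\Sigma$ and $|\Sigma^{(j)}|^2\lesssim\Sigma$. Define $f$ by $f(0)=0$ and $f'(e)=\sigma:=\Sigma(\log(e/\theta^2)/\log\kappa^2)$, and set
\[
h(e)=2ef''(e),\qquad\Psi(v,e)=f(e)+h(e)(e-v^2).
\]
We have $\Psi_e=\sigma+h+h'k$, with $h\ge0$ and $0\le k\le e$. So $\Psi_e\ge\sigma/2$ if $\kappa$ is a large enough absolute constant. Also
\[
(e-\kappa^2\theta^2)_+\le\Psi\lesssim e\1_{\{e\ge\theta^2\}},\qquad|\Psi_v|+|\Psi_e|\lesssim\sqrt\sigma,\qquad|\Psi''|\lesssim\sqrt\sigma\,\1_\Omega,
\]
where $\Psi''$ is the Hessian. The purpose of $h$ is the cancellation
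\begin{equation}\label{null}
\Psi_{vv}+4v\Psi_{ve}+4v^2\Psi_{ee}=4k\,(v^2h''-f'').
\end{equation}
Let $P(x,y)=\Psi+\Psi_v(w_3(y)-v)+\Psi_e(|w(y)|^2-e)$, with $v,e$ evaluated at $x$. Since $\dive\ov U=0$, the chain rule gives
\begin{equation}\label{chain}
\partial_t\Psi+\dive\ov{UP}-\Delta\Psi+2\Psi_ed=\mathcal R+\Psi_vr_1+\Psi_er_2,
\end{equation}
where $\mathcal R=\nabla\Psi_v\cdot A+\nabla\Psi_e\cdot(2vA+J)$. By \eqref{null} and $\nabla e=2v\nabla v+\nabla k$,
\[
|\mathcal R|\lesssim\sqrt\sigma\,\1_\Omega\bigl(k|\nabla v\cdot A|+|\nabla v\cdot J|+|\nabla k\cdot A|+|\nabla k\cdot J|\bigr).
\]
On $\Omega$ we have $\sqrt k\lesssim\min(1,\mu)$. Insert \eqref{grad} and \eqref{flux}, and distinguish $\mu\le1$ from $\mu\ge1$:
\begin{align*}
|\mathcal R|&\lesssim\sqrt\sigma\,\1_\Omega\bigl(\Theta g\mu(\sqrt d+\mu/\ell)+\ell^{-2}\sqrt k\,\mu^3\bigr)\\
&\lesssim\sqrt\sigma\,\1_\Omega\,\Theta\bigl(\ell^{-1}\sqrt d\,\mu^{5/3}+\ell^{-2}\mu^{10/3}\bigr).
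\end{align*}
Therefore $|\mathcal R|\le\frac14\sigma d+C\Theta^2\ell^{-2}\mu^{10/3}\1_\Omega$.

\emph{Integration against $\phi$.} Near $t=-T_*$ we have $e\lesssim\|\rho\|_3W^{-2}\ll\theta^2$, so $\Psi=0$. Next, $\Psi+\ov{|P|}+W^{-1}|\ov{U_3P}|\lesssim\nu$. Thus the terms $\Psi(\partial_t+\Delta)\phi$ and $\ov{U_3P}\,\partial_3\phi$ are $O(\phi\nu/R)$.

For the horizontal flux, use Lemma \ref{stream} with $\ell=1$, and integrate by parts using $(\nabla_x+\nabla_y)\rho(x-y)=0$. We have
\[
\nabla_xP=(w_3-v)\nabla\Psi_v+(|w|^2-e)\nabla\Psi_e,\qquad\nabla_yP=\Psi_v\nabla w_3+\Psi_e\nabla|w|^2,
\]
and the averages of their moduli are $O(\sqrt{\sigma d\nu})$. Hence
\[
\Bigl|\int\ov{U_hP}\cdot\nabla_h\phi\Bigr|\le\frac{C\Lambda}R\int\phi\bigl(\nu+\sqrt{\sigma d\nu}\bigr)\le\frac14\int\phi\sigma d+\frac C\Lambda\int\phi\nu .
\]
The lemma now follows from \eqref{chain} and \eqref{rem}, since $2\Psi_e\ge\sigma$, and $\sigma=1$ for $e\ge\kappa^2\theta^2$.
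\end{proof}

\subsection{Summing the errors over scales}
The first term in Lemma \ref{entropy} is summable in $\ell$, and the sum involves only the dissipation above a lower level. This is the content of the next lemma, in which time is fixed.

\begin{lemma}\label{sum}
Let $a$ be a smooth bounded function on $\R^3$ such that, for all $r>0$,
\begin{equation}\label{stiff}
|\eta_r*a|\lesssim r^{-1},\qquad|\partial_3\eta_r*a|\lesssim W^{-1}r^{-2}.
\end{equation}
Fix $\vartheta,C_1>0$. Let $\mathcal I=\int\phi|\nabla a|^2\1_{\{|a|>\v\vartheta\}}$ and
\[
O_\ell(x)=\int\!\!\int\rho(x-y)\rho(x-y')\,|a(y)-a(y')|^{10/3}\,dy\,dy' .
\]
Then, summing over dyadic $\ell\in[W^{-1/50},1]$,
\[
\int\phi|a|^{10/3}\1_{\{|a|\ge2\vartheta\}}+\sum_\ell\ell^{-2}\int\phi\,O_\ell\,\1_{\{16\vartheta^2\le\ov{a^2}\le C_1\}}\lesssim\mathcal I .
\]
\end{lemma}
\begin{proof}
Let $b=\operatorname{sgn}(a)(|a|-\vartheta)_+$ and $G=\mathcal M_{2r_0}(\nabla b)$, so that $\int\phi G^2\lesssim\mathcal I$. If $|a(y)|\ge2\vartheta$, then $|a-a(y)|\le3|b-b(y)|$ everywhere. By \eqref{hed},
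\begin{equation}\label{one}
|a(y)-\eta_r*a(y'')|\lesssim rG(y)\quad\text{if }|a(y)|\ge2\vartheta,\ |y-y''|\le r\le r_0 .
\end{equation}
In particular $|a(y)|\le C/r+CrG(y)$. Fix $r_0$ so large that $C/r_0\le\vartheta$. On $\{|a|\ge2\vartheta\}$ we then have $G\gtrsim1$ and, optimizing in $r$, $|a|\lesssim\sqrt G$. This proves the bound on the first integral.

Call a pair $(y,y')$ \emph{high} if $\max(|a(y)|,|a(y')|)\ge3\vartheta$, and set $G_*=G(y)+G(y')$. For a high pair and any $r\ge|y_h-y_h'|$,
\begin{equation}\label{two}
|a(y)-a(y')|\lesssim rG_*+\frac{|y_3-y_3'|}{Wr^2}.
\end{equation}
This is clear if $r>r_0$, as the left side is $O(G_*)$. Let $r\le r_0$ and $|a(y)|\ge3\vartheta$. By \eqref{one} with $y''=(y'_h,y_3)$ and by \eqref{stiff}, the right side controls $|a(y)-\eta_r*a(y')|$. If $|a(y')|\ge2\vartheta$, we conclude by \eqref{one} at $y'$. Otherwise \eqref{hed} gives $|\eta_r*a(y')|\le2\vartheta+CrG(y')$, and we use $|a(y)-a(y')|\le5(|a(y)|-2\vartheta)$.

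Now fix $x$ with $16\vartheta^2\le\ov{a^2}(x)\le C_1$, and a high pair. Put $s=\max(s(x-y),s(x-y'))$ and $\lambda=\ell G_*$. Taking $r=2s\ell\max(1,\lambda^{-1/3})$ in \eqref{two}, we get
\begin{equation}\label{low}
|a(y)-a(y')|\lesssim s\max(\lambda^{2/3},\lambda).
\end{equation}
For large $\lambda$ we use the upper bound on $\ov{a^2}$. Let $r\le\ell$ and $\alpha=|\eta_r*a(y)|$. By \eqref{stiff}, $\eta_r*a^2\ge\alpha^2/4$ on a vertical segment through $y$ of length $cW\min(\alpha r^2,\ell^2)$. Integration along this segment gives
\[
\alpha^2\,W\min(\alpha r^2,\ell^2)\lesssim r^{-2}\,W\ell^4\exp(s)\,\ov{a^2}(x),
\]
whence $\alpha\lesssim\exp(s/2)(\ell/r)^{4/3}$. The same holds at $y'$, so by \eqref{one}
\[
|a(y)|+|a(y')|\lesssim\exp(s/2)(\ell/r)^{4/3}+\lambda r/\ell .
\]
If $\lambda\ge\exp(s/2)$, choose $r/\ell=(\exp(s/2)/\lambda)^{3/7}$. Otherwise use \eqref{low}. In all cases
\[
|a(y)-a(y')|\lesssim s\exp(3s/14)\min(\lambda^{2/3},\lambda^{4/7}).
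\]
Let $\Xi(\lambda)=\min(\lambda^{20/9},\lambda^{40/21})$ and $\rho^\sharp=(W\ell^4)^{-1}\exp(-s(\cdot)/5)$. Since $s^{10/3}\exp(5s/7)\lesssim\exp(4s/5)$, the high pairs contribute at most $C\rho^\sharp*\Xi(\ell G)$ to $O_\ell(x)$.

The other pairs are controlled by the high ones. Indeed, $\ov{a^2}\ge16\vartheta^2$ implies $\ov{(|a|-3\vartheta)_+^{10/3}}\ge\vartheta^{10/3}$. So for each $y$ with $|a(y)|<3\vartheta$, the integral in $y'$ over high pairs is at least $\vartheta^{10/3}$, and the rest is at most $(6\vartheta)^{10/3}$.

Finally $\rho^\sharp*\phi\lesssim\phi$, and $\sum_\ell\ell^{-2}\Xi(\ell G)\lesssim G^2$ because $40/21<2<20/9$.
\end{proof}

\subsection{From the entropy inequality to the improved bound}
We combine the last two lemmas into an iteration step.

\begin{lemma}\label{step}
Fix $\theta>0$ and $0<\gamma\le1/100$. For $W$ large and $\ell'\in[W^{-2\gamma},W^{-\gamma}]$, there is $\ell\in[W^{-\gamma/50},W^{-\gamma/100}]$ such that
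\[
(\mathcal N+\mathcal D)(\ell,\kappa\theta)\lesssim\Lambda^{-2/q}\,\mathcal D(\ell',\theta/8)+W^{-\gamma/6}.
\]
\end{lemma}
\begin{proof}
Let $a$ be the average of $w_3$ at scale $\ell'$, and $\vartheta=\theta/8$. Then \eqref{stiff} follows from \eqref{dual} and $\partial_3u_3=-\dive_hu_h$. At scale $\ell'$ we have $a^2\le e$ and $|\nabla a|^2\le d$, so $\int\mathcal I\,dt\le\mathcal D(\ell',\vartheta)$.

Let $w^\flat=w-(0,0,a)$. Comparing $w_3$ with $\eta_r*w_3$, which also satisfies the second bound in \eqref{stiff}, we find $\|w_3-a\|_{2,*}\lesssim(r+\ell')\Lambda^4+\ell'^2/r^2$. Take $r=\ell'^{2/3}$ and use Lemma \ref{energy}:
\[
\|w^\flat\|_{2,*}\lesssim\ell'^{2/3}\Lambda^C,\qquad\|w^\flat\|_{4,*}\lesssim\Lambda^C,\qquad\text{hence}\quad\|w^\flat\|^{10/3}_{10/3,*}\lesssim\ell'^{4/9}\Lambda^C .
\]

Now let bars denote averages at a dyadic scale $\ell$ in the stated range, and let $\mathcal Z=\{\ov{|w^\flat|^2}>\theta^2/4\}$. By the inequalities of H\"older and Chebyshev,
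\[
\|(\mu^{10/3}+\nu)\1_{\mathcal Z}\|_{1,*}\lesssim\|w\|_{4,*}^{10/3}\,\|\1_{\mathcal Z}\|_{1,*}^{1/6}\lesssim\ell'^{2/9}\Lambda^C .
\]
Outside $\mathcal Z$, $e\ge\theta^2$ implies $\ov{a^2}\ge16\vartheta^2$, and $\ov{a^2}\lesssim1$ on $\Omega$. There we have
\[
\mu^{10/3}\lesssim O_\ell+\ov{|w^\flat|^{10/3}},\qquad\nu\lesssim\ov{|a|^{10/3}\1_{\{|a|\ge2\vartheta\}}}+\ov{|w^\flat|^{10/3}}.
\]
The range contains at least $c\gamma\Lambda$ dyadic scales. By Lemma \ref{sum}, integrated in time, one of them satisfies
\[
\ell^{-2}\iint_{\Omega\setminus\mathcal Z}\phi\,O_\ell\lesssim\Lambda^{-1}\mathcal D(\ell',\vartheta).
\]
For this $\ell$, Lemmas \ref{entropy} and \ref{sum} give
\[
(\mathcal N+\mathcal D)(\ell,\kappa\theta)\lesssim\frac{\Theta^2}\Lambda\mathcal D(\ell',\vartheta)+\ell^{-2}\ell'^{2/9}\Lambda^C+W^{-1/10}.
\]
This is the claim, since $\Theta^2/\Lambda=\Lambda^{-2/q}$ and $\frac29-\frac1{25}>\frac16$.
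\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
By Lemma \ref{energy}, $\mathcal D\lesssim R^4\Lambda^8=\Lambda^{16}$ at every scale and level. Fix an integer $n>8q$, and let $\theta_j=\frac1{10}(8\kappa)^{j-n}$ for $0\le j\le n$. Start from $\ell'=W^{-1/100}$ and apply Lemma \ref{step} with $\gamma=100^{-j-1}$ and $\theta=8\theta_j$, for $j=0,\dots,n-1$. We obtain a scale $\ell$, tending to zero as $W\to\infty$, such that
\begin{equation}\label{end}
\mathcal N(\ell,1/10)\lesssim\Lambda^{16-2n/q}\longrightarrow0 .
\end{equation}

Suppose that $|S(1)w_3(0,0)|\ge1/2$. We have $|\nabla S(1)w_3|\lesssim1$ and $|\partial_3S(1)w_3|\lesssim1/W$. So at $t=0$ the function $S(1)v=\rho*S(1)w_3$ has modulus at least $1/3$ on a segment $\{x_h=0,\ |x_3|\le cW\}$. As $|v|\le\frac1{10}+(e-\frac1{100})_+^{1/2}$, Jensen's inequality gives $S(1)(e-\frac1{100})_+\ge1/25$ on this segment. The mean of the heat kernels centred on the segment is $O(\phi(\cdot,0))$. Hence $\mathcal N(\ell,1/10)\gtrsim1$, which contradicts \eqref{end} for large $W$. This proves Proposition \ref{key}, and with it Theorems \ref{th1}, \ref{th2} and \ref{th3}.
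\end{proof}

\end{document}
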